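\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Instability of supersonic boundary layers]{Nonlinear instability of boundary layers in the entire supersonic regime}
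\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a shear boundary layer in a two-dimensional isentropic gas is unstable as soon as the outer stream is supersonic. For every Mach number $m>1$ and every increasing profile, concave ones included, the inviscid linearization has growing acoustic modes. For concave profiles the threshold $m=1$ is sharp. We then show that a growing inviscid mode produces an instability of order one in the Navier--Stokes equations with no-slip condition. Without any added force, an initial perturbation of size $e^{-cT/\sqrt\nu}$ changes the density and the velocity at time $T$ by an amount independent of the viscosity $\nu$. Hence supersonic layers are unstable in every non-analytic Gevrey class. We also construct a smooth force, independent of $\nu$, for which Prandtl's ansatz fails for a gas starting from rest. The proof combines a winding number argument at high frequency with a power series construction of the unstable manifold, in coordinates that move vertically with the gas.
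\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
We study isentropic viscous flow in $\Omega=\mathbb T\times\R_+$, where $\mathbb T=\R/2\pi\mathbb Z$:
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\nabla\cdot(\rho\bu)=0,\\
\rho(\p_t\bu+\bu\cdot\nabla\bu)+\nabla P(\rho)=\nu\Delta\bu+\lambda\nu\nabla\div\bu+\rho\bF,\\
\bu|_{y=0}=\mathbf 0 .
\end{cases}
\end{equation}
Here $\bu=(u,v)$, $\nu$ is the inverse Reynolds number, and $\lambda\ge0$. The pressure law $P$ is real analytic on $(0,\infty)$, with $P'>0$. A stream of unit density and unit speed has Mach number $m=P'(1)^{-1/2}$. Prandtl's theory predicts that, as $\nu\to0$, the tangential velocity forms a layer of thickness $\sqrt\nu$ at the wall, while the density converges uniformly to that of the Euler flow.

For incompressible fluids the range of validity of this prediction is fairly well understood. It holds for analytic data, by Sammartino--Caflisch \cite{SC}. Concave layers are stable in the Gevrey class $3/2$, by G\'erard-Varet--Maekawa--Masmoudi \cite{GMM1,GMM2}, and this index matches the Tollmien--Schlichting waves of Grenier--Guo--Nguyen \cite{GGN}. Profiles that are unstable for the Rayleigh equation behave much worse. For these, Grenier \cite{Gr} obtained a nonlinear instability of size $\nu^{1/4}$. Grenier--Nguyen \cite{GN} reached size one in $L^\infty$, for an analytic profile and with a small additional force. See Bian--Grenier \cite{BG} for the weaker instabilities of Rayleigh-stable profiles.

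Less is known for gases. Wang--Wang--Zhang \cite{WWZ} justified the expansion for analytic data. Subsonic Tollmien--Schlichting waves were constructed by Yang--Zhang \cite{YZ} and Masmoudi--Wang--Wu--Zhang \cite{MWWZ1}. For steady subsonic flow, Li--Yang--Zhang \cite{LYZ} proved structural stability of shear layers in Sobolev spaces, and Guo--Wang \cite{GW} justified Prandtl expansions with a thermal layer. The authors of \cite{LYZ} point out that no time-dependent stability theorem was available below analytic regularity, and they regard the steady subsonic problem as a first step toward one.

In supersonic flow, sound can be trapped between the wall and the outer stream. Following Lees--Lin \cite{LL}, Mack \cite{Ma} found by computation that these trapped waves grow. Masmoudi--Wang--Wu--Zhang \cite{MWWZ2} constructed such modes rigorously for the inviscid linearized equations and a class of profiles; see also \cite{WWWZ} for free shear layers. To our knowledge it has not been shown that Mack modes survive viscosity and the no-slip condition. Nor do we know of a nonlinear instability of order one for any compressible boundary layer. {\it We address two questions. Can a monotone supersonic layer be stable below analytic regularity? And does the acoustic instability actually destroy Prandtl's ansatz?} The answers are no and yes.

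\subsection{Main results}
Let $Y=y/\sqrt\nu$ and $e_1=(1,0)$. The shear flow
\begin{equation}\label{shear}
(\rho_s,\bu_s)=\big(1,U_s(t,Y)e_1\big),\qquad \p_tU_s=\p_Y^2U_s+f(t,Y),\qquad U_s(t,0)=0,
\end{equation}
solves \eqref{NS} with $\bF=fe_1$. We assume that $U_s$ and $f$ are real valued and that, for some $r_0>0$, the following holds.
\begin{itemize}
\item[(H)] The map $t\mapsto U_s(t,\cdot)$ extends holomorphically to $|t|<r_0$, with values in $C^j_b([0,\infty))$ for every $j$. The function $f$ extends to a bounded holomorphic function on $\{|t|<r_0,\ \operatorname{dist}(Y,\R_+)<r_0\}$. The profile $U_0=U_s(0,\cdot)$ has a limit as $Y\to\infty$.
\end{itemize}
The main case is $f=0$. Every solution of the heat equation with a bounded datum having a limit at infinity satisfies (H) after a positive shift of time. An example is the layer $\operatorname{erf}(Y/2\sqrt{1+t})$ on an impulsively started plate. The steady layers of \cite{LYZ}, for which $f=-U_s''$, satisfy (H) when $U_s$ is bounded and holomorphic in a uniform neighborhood of $\R_+$.

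An \emph{unstable mode} of a profile $U$, with wave number $k\in\R$ and exponent $s$, $\Re s>0$, is a nonzero solution $(h,p)\in L^2(\R_+)^2$ of
\begin{equation}\label{Ray}
h'+\Big(m^2+\frac{k^2}{\omega^2}\Big)p=0,\qquad p'+\omega^2h=0,\qquad h(0)=0,\qquad \omega=s+ikU(Y).
\end{equation}
This is the compressible Rayleigh equation, written for the vertical displacement $h$ and the pressure $p$. We consider profiles $U\in C_b^\infty([0,\infty))$ such that
\begin{equation}\label{mono}
U(0)=0,\qquad U<1,\qquad \lim_{Y\to\infty}U(Y)=1,\qquad U'(Y)>0\ \text{ for large }Y .
\end{equation}
This includes every profile that increases from $0$ to $1$ with $U'>0$.

\begin{theorem}[Sharp Mach threshold]\label{T1}
Let $U$ satisfy \eqref{mono}.
\begin{itemize}
\item[(i)] If $m>1$, then $U$ has an unstable mode for every sufficiently large $k$.
\item[(ii)] If $m\le1$ and $U''\le0$, then $U$ has no unstable mode.
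\end{itemize}
\end{theorem}

By a \emph{strong solution} we mean one with $\inf\rho>0$ and
\[
\rho-1\in C_tH^2,\qquad \bu-\bu_s\in C_tH^2\cap L^2_tH^3,\qquad \p_t(\bu-\bu_s)\in C_tL^2\cap L^2_tH^1 .
\]
We take for granted the classical local theory \cite{MN,Va,CCK}, in which $\bu_s$ only adds smooth bounded coefficients. Suppose that the initial perturbation lies in $H^2\times(H^2\cap H^1_0)$, that the initial density is bounded below by a positive constant, and that $\bF-fe_1\in C_tH^1\cap C^1_tL^2$. Then there is a unique local strong solution. It continues as long as the $H^2$ norm of the perturbation and $\sup\rho^{-1}$ remain bounded.

\begin{theorem}[Nonlinear instability]\label{T2}
Let $U_s$ satisfy {\rm(H)}, and suppose that $U_0$ has an unstable mode. In particular, it suffices that $m>1$ and that $U_0$ satisfy \eqref{mono}. There are positive constants $\delta,\alpha,c,C,T_0$ with the following property.

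Let $j\ge2$, let $\nu$ be small enough depending on $j$, and let $\nu^{1/4}\le T\le T_0$. Then there is a smooth perturbation $(\tilde\rho_0,\tilde\bu_0)$, with $\tilde\bu_0|_{y=0}=\mathbf0$, which is a trigonometric polynomial in $x$ of degree at most $C\nu^{-1/2}$ and satisfies
\begin{equation}\label{small}
\|(\tilde\rho_0,\tilde\bu_0)\|_{H^j(\Omega)}\le e^{-cT/\sqrt\nu}.
\end{equation}
The strong solution of \eqref{NS} with force $\bF=fe_1$ and datum $(1+\tilde\rho_0,\bu_s(0)+\tilde\bu_0)$ exists on $[0,T]$. With $k_\nu=\lceil\alpha/\sqrt\nu\,\rceil$, it satisfies
\begin{equation}\label{big}
\sup_x\big|\rho(T,x,0)-1-\delta\cos(k_\nu x)\big|\le\frac\delta2,\qquad
\|\bu(T)-\bu_s(T)\|_{L^\infty(\Omega)}\ge c\,\delta .
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Let $0<\beta<1$ and $R>0$. Take $T=\nu^\theta$ with $0<\theta<\min\{\frac14,\frac{1-\beta}2\}$. Then $e^{R|D_x|^\beta}(\tilde\rho_0,\tilde\bu_0)$ is smaller in $H^j$ than every power of $\nu$, and $T\to0$. So for $m>1$ there is no analogue of the Gevrey stability theorems \cite{GMM1,GMM2}, for any Gevrey index larger than one and any increasing profile.
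\item[(ii)] For fixed $T$, the datum is exponentially small even in the tangentially analytic norm of radius $cT/(2C)$. Thus the time of validity of Prandtl's ansatz is at most proportional to the radius of analyticity.
\item[(iii)] The first sentence of Theorem \ref{T2} makes no assumption on $m$, so it also covers subsonic layers with a Rayleigh instability.
\item[(iv)] For $f=-U_s''$, the theorem is a viscous and nonlinear form of the supersonic instability mentioned in \cite[Remark 1.1]{LYZ}. It concerns the evolution and says nothing about solvability of the steady problem. We do not treat heat conduction or $x$-dependent layers. Nor is \eqref{big} an obstruction to the inviscid limit in $L^2$.
\end{itemize}
\end{remark}

The perturbation in Theorem \ref{T2} depends on $\nu$. In the next result all the data are fixed. A gas at rest is accelerated by the uniform force $e_1$, so that the outer stream has speed $t$ and is supersonic at $t=1$.

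\begin{theorem}[Failure of Prandtl's ansatz for a fixed smooth force]\label{T3}
Let $m>1$. There are $\delta,\alpha>0$ with the following property. For every $j_0\in\mathbb N$ and $\eta>0$ there exist a force $\bG\in C_b^\infty([0,\infty)\times\overline\Omega)$ and sequences $\nu_j\to0$, $t_j\downarrow1$, such that $\bG=\mathbf0$ for $t\le1$ and $\|\bG\|_{C^{j_0}}\le\eta$. The strong solution of \eqref{NS} with $\nu=\nu_j$, datum $(1,\mathbf0)$ and force $\bF=e_1+\bG$ exists on $[0,t_j]$, and
\[
\sup_x\big|\rho^{\nu_j}(t_j,x,0)-1-\delta\cos(k_{\nu_j}x)\big|\le\frac\delta2,\qquad k_\nu=\lceil\alpha/\sqrt\nu\,\rceil .
\]
In particular, there is no $T>1$ for which the densities converge uniformly on $[0,T]\times\overline\Omega$ to a continuous function as $\nu\to0$.
\end{theorem}

\subsection{Strategy of proof}
Put $\mu=\sqrt\nu$, and measure time and both space variables in units of $\mu$.

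\smallskip
(i) \underline{\it Acoustic modes.} At high frequency, a sound wave trapped at the wall communicates with its critical layer only through an exponentially small tail. If $U''<0$ at that layer, the wave gains energy there. This is Miles' mechanism for wind waves \cite{Mi}, which was made rigorous for water waves in \cite{BSWZ}. In contrast with \cite{MWWZ2}, we do not construct the mode by gluing local solutions. We use only the exact sign of the energy flux, and conclude by a homotopy of boundary conditions. Since $U'$ is integrable, a concave point is always available. Part (ii) of Theorem \ref{T1} is a case of Ripa's criterion \cite{Ri}.

\smallskip
(ii) \underline{\it The unstable manifold.} At amplitude one, the mode creates a sublayer with gradients of size $\mu^{-1/2}$. An approximate solution of polynomial accuracy is then insufficient. As in \cite{GN}, we expand in powers of the amplitude and prove convergence uniformly in $\mu$. Our implementation is different. We use a vertical coordinate that moves with the gas, an idea going back to Starr \cite{St}. This removes the transport term $v\p_Y$, so that neither analyticity in $Y$ nor a vorticity formulation is needed. Each coefficient solves an acoustic system weakly coupled to a heat equation. At degree $n$, the solution operator gains the factor $n$ that the nonlinearity loses. A similar gain is behind the time analyticity of Euler trajectories \cite{ZF}.

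\smallskip
(iii) \underline{\it The drift of the layer.} The profile changes on the slow time $\tau=\mu t$. We treat $\tau$ as one more variable of the series and truncate at degree $N\sim\eps/\mu$. Then $\mu\p_\tau$ is a small bounded operator, and the truncation error is $O(2^{-N})$ up to powers of $\mu$. This combines the parameterization method \cite{CFL} with the optimal truncation used in adiabatic theory \cite{Ne}. Multiple eigenvalues are allowed.

\smallskip
(iv) \underline{\it Exact solutions.} The error is small enough to absorb the crude Gronwall factor of the relative energy estimate \cite{FJN}. The Matsumura--Nishida estimates \cite{MN}, applied at the viscous scale, turn this $L^2$ bound into an $H^2$ bound. Hence no additional force is needed.

\smallskip
These steps are carried out in Section \ref{S2}, Sections \ref{S3}--\ref{S4} and Section \ref{S5}.

\smallskip
{\bf Notations:} We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. The constants are independent of the large and small parameters in use. A bound $\mu^{-C}$ means a bound by some power of $\mu^{-1}$, for small $\mu$. The $L^2$ norm is denoted by $\|\cdot\|$, and $\cV=\Delta+\lambda\nabla\div$.

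\section{Unstable acoustic modes}\label{S2}
Let $m>1$ and let $U$ satisfy \eqref{mono}. With $s=-ikc$ and $k>0$, the system \eqref{Ray} becomes
\begin{equation}\label{peq}
\big((U-c)^{-2}p'\big)'=k^2\big((U-c)^{-2}-m^2\big)p,\qquad p'(0)=0 .
\end{equation}
We look for a solution with $\Im c>0$.

Choose $Y_0$ such that $U'>0$ on $[Y_0,\infty)$, $U\le U(Y_0)$ on $[0,Y_0]$, and $U(Y_0)>\max\{1/m,1-1/m\}$. Let $Y_1=Y_0+1$. Since $U'$ is positive and integrable on $[Y_1,\infty)$, there is $Y_2>Y_1$ with $U''(Y_2)<0$. Put
\[
c_0=U(Y_2),\qquad Q=\{|\Re c-c_0|\le d_0,\ 0\le\Im c\le d_0\},\qquad A=1-m^2(U-c)^2 .
\]
For small $d_0$, the following properties hold uniformly in $c\in Q$.
\begin{itemize}
\item A real $c\in Q$ is attained by $U$ at exactly one point $Y_c$. This point lies near $Y_2$, and $U''(Y_c)<0$.
\item On $[Y_0,\infty)$ we have $\Re A\gtrsim1$ and $|\arg A|\le\pi/16$.
\item On $[0,Y_1]$ we have $\Re(c-U)\gtrsim1$ and $|\arg(c-U)|\le\pi/16$.
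\item On $[Y_0,Y_1]$ we have $\Re(c-U)^{-2}-m^2\gtrsim1$.
\end{itemize}

\subsection{The outer problem}
\begin{lemma}\label{Louter}
For large $k$ there is a function $G$, continuous on $Q$ and holomorphic in its interior, such that
\[
\Re G<0,\qquad |G|\lesssim k\quad\text{on }Q,\qquad \Im G<0\quad\text{on }Q\cap\R .
\]
For $c\in Q$ with $\Im c>0$, the differential equations in \eqref{Ray} have a square integrable solution on $[Y_1,\infty)$ with $p(Y_1)\ne0$ and $(U-c)^{-2}p'=G(c)p$ at $Y_1$.
\end{lemma}
\begin{proof}
In terms of $\phi=(U-c)h$, the equations read
\[
p=\frac{(U-c)\phi'-U'\phi}{A},\qquad -(A^{-1}\phi')'+k^2\phi+\frac{q_c}{U-c}\phi=0,\qquad q_c=(A^{-1}U')' .
\]
On $H^1(Y_1,\infty)$, with norm $\|\phi\|_k^2=\|\phi'\|^2+k^2\|\phi\|^2$, consider the form
\[
\mathfrak b_c(\phi,\chi)=\int_{Y_1}^\infty A^{-1}\phi'\bar\chi'+k^2\phi\bar\chi+\frac{q_c}{U-c}\phi\bar\chi .
\]
For $g\in H^1$ supported in a fixed neighborhood of $Y_2$,
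\[
\int\frac{g}{U-c}=-\int\log(U-c)\Big(\frac g{U'}\Big)' .
\]
The logarithm extends continuously to $c\in Q$ with values in $L^2_{loc}$. For real $c$ its imaginary part is $-\pi\mathbf 1_{U<c}$. Since $\|\phi\|_\infty\lesssim k^{-1/2}\|\phi\|_k$, the last term of $\mathfrak b_c$ extends continuously to $Q$ and is $O(k^{-1/2})\|\phi\|_k\|\chi\|_k$. So $\mathfrak b_c$ is uniformly coercive for large $k$. For real $c$ we have $q_c(Y_c)=U''(Y_c)$, and hence
\begin{equation}\label{flux}
\Im\mathfrak b_c(\phi,\phi)=\pi\frac{U''(Y_c)}{U'(Y_c)}|\phi(Y_c)|^2 .
\end{equation}

Let $\phi_c$ satisfy $\phi_c(Y_1)=1$ and $\mathfrak b_c(\phi_c,\chi)=0$ for all $\chi\in H^1_0$. The trace inequality and comparison with $e^{-k(Y-Y_1)}$ give $\|\phi_c\|_k^2\simeq k$. The function
\[
b(c)=\mathfrak b_c(\phi_c,\phi_c)=-A^{-1}\phi_c'(Y_1)
\]
is continuous on $Q$ and holomorphic in its interior. It satisfies $|b|\simeq k$ and $|\arg b|\le\pi/8$.

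We claim that $\phi_c(Y_c)\ne0$ for real $c$. Suppose not. Testing with $\phi_c\mathbf 1_{Y>Y_c}$ shows that $\phi_c=0$ on $[Y_c,\infty)$. By Hardy's inequality $\phi_c/(U-c)\in L^2$. So $\phi_c\in H^2$ and $\phi_c'(Y_c)=0$. Since $|\phi_c(Y)/(U-c)|\lesssim\sup_{[Y,Y_c]}|\phi_c'|$, Gronwall's inequality gives $\phi_c\equiv0$, a contradiction. Thus $\Im b<0$ on $Q\cap\R$, by \eqref{flux}.

Finally, $p'=k^2(U-c)\phi$, so the required ratio is
\[
G(c)=-\frac{k^2}{(U-c)^2\,b(c)+(U-c)U'/A}\bigg|_{Y=Y_1}.
\]
The second term in the denominator is bounded, and it is real for real $c$. All the assertions follow.
\end{proof}

\subsection{The inner problem}
Let $p_c$ solve \eqref{peq} on $[0,Y_1]$ with $p_c(0)=1$. It is holomorphic in $c$ in a neighborhood of $Q$, and real for real $c$. For $g\in\mathbb C$ put
\[
D(c,g)=\big((U-c)^{-2}p_c'-gp_c\big)(Y_1).
\]
A zero of $D(c,G(c))$ with $\Im c>0$ gives an unstable mode. If $D(c,g)=0$, then $p=p_c$ satisfies, for every $\chi\in H^1(0,Y_1)$,
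\begin{equation}\label{inner}
\mathfrak t_c(p,\chi)-m^2\int_0^{Y_1}p\bar\chi=\frac{g}{k^2}\,p(Y_1)\bar\chi(Y_1),\qquad
\mathfrak t_c(p,\chi):=\int_0^{Y_1}\frac{k^{-2}p'\bar\chi'+p\bar\chi}{(c-U)^2}.
\end{equation}
For real $c$, the form $\mathfrak t_c$ defines a self-adjoint Neumann operator. Let $\Sigma(c)=\{\Lambda_1(c)<\Lambda_2(c)<\cdots\}$ be its spectrum.

\begin{lemma}\label{Lloc}
There is $\kappa_1>0$ such that, if $c\in Q$, $\Re g\le0$, $|g|\lesssim k$ and $D(c,g)=0$, then
\[
\Im c+\operatorname{dist}\big(m^2,\Sigma(\Re c)\big)\lesssim e^{-\kappa_1k}.
\]
\end{lemma}
\begin{proof}
Take $\chi=e^{2\kappa_2k(Y-Y_0)_+}p$ in \eqref{inner}, with $\kappa_2$ small, and take real parts. The boundary term has a favorable sign, and $\Re(c-U)^{-2}-m^2\gtrsim1$ on $[Y_0,Y_1]$. Therefore
\[
\int_0^{Y_1}e^{2\kappa_2k(Y-Y_0)_+}\big(k^{-2}|p'|^2+|p|^2\big)\lesssim\|p\|^2 .
\]
The trace inequality on $[Y_1-1/k,Y_1]$ gives $|p(Y_1)|^2\lesssim ke^{-2\kappa_2k}\|p\|^2$.

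Next take $\chi=p$ and imaginary parts. Since $-\Im(c-U)^{-2}\simeq\Im c$, we obtain $\Im c\lesssim e^{-2\kappa_2k}$. It follows that
\[
\Big|\mathfrak t_{\Re c}(p,\chi)-m^2\int_0^{Y_1} p\bar\chi\Big|\lesssim e^{-\kappa_2k}\|p\|\,\mathfrak t_{\Re c}(\chi,\chi)^{1/2}
\]
for all $\chi$. The spectral theorem completes the proof.
\end{proof}

{\bf Proof of Theorem \ref{T1}(i):}
Since $-\p_c\mathfrak t_c(p,p)\simeq\mathfrak t_c(p,p)$, we have $-\Lambda_n'\simeq\Lambda_n$. By the min-max principle, $\Lambda_n\gtrsim(n-1)^2/k^2$. Hence the set
\[
\mathcal C=\{c\in Q\cap\R: m^2\in\Sigma(c)\}=\{c\in Q\cap\R:D(c,0)=0\}
\]
has $O(k)$ elements.

Since $mc_0>1$, there is a real $\xi$ with $1+\xi^2=m^2c_0^2$. Let $0\ne\zeta\in C_c^\infty(1,2)$. The quasimode $\zeta(k^{1/2}Y)e^{ik\xi Y}$ shows that $\operatorname{dist}(m^2,\Sigma(c_0))\lesssim k^{-1/2}$. So there is $c_*\in\mathcal C$ with $|c_*-c_0|\lesssim k^{-1/2}$.

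By the pigeonhole principle, there are $c_-<c_0<c_+$ with $d_0/3\le|c_\pm-c_0|\le2d_0/3$ and $\operatorname{dist}(c_\pm,\mathcal C)\gtrsim1/k$. Then also $\operatorname{dist}(m^2,\Sigma(c_\pm))\gtrsim1/k$. Fix a large $k$, and consider on the rectangle $Q'=\{c\in Q:c_-\le\Re c\le c_+\}$ the functions
\[
D\big(c,(1-\theta)G(c)-i\theta\eta\big),\qquad 0\le\theta\le1,
\]
where $0<\eta<1$. By Lemma \ref{Lloc}, they do not vanish on the top side or on the vertical sides. They do not vanish on the bottom side either. Indeed, there the second argument has negative imaginary part, while $p_c(Y_1)$ and $p_c'(Y_1)$ are real and not both zero. By the argument principle, $D(c,G(c))$ and $D(c,-i\eta)$ have the same number of zeros in $Q'$.

For small $\eta$, Hurwitz's theorem gives a zero $c$ of $D(\cdot,-i\eta)$ close to $c_*$. For this zero $p_c(Y_1)\ne0$. So \eqref{inner} gives $\Im\mathfrak t_c(p_c,p_c)<0$, which forces $\Im c>0$. Hence $D(c,G(c))$ has a zero in the interior of $Q'$. \qed

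\subsection{Bounds on unstable modes}\label{S23}
In this subsection $U$ is any profile in $C_b^\infty$. There is no unstable mode with $k=0$, because then $p=e^{-msY}$ and $h(0)\ne0$.

Given an unstable mode with $k\ne0$, put $u=-ikp/\omega-U'h$ and $v=\omega h$. Multiply $(u,v,p,h)$ by $e^{st+ikx}$ and take real parts. With $\cD_0=\p_t+U\p_x$, the resulting functions satisfy
\[
\cD_0u+U'v+p_x=0,\quad \cD_0v+p_Y=0,\quad m^2\cD_0p+u_x+v_Y=0,\quad \cD_0h=v ,
\]
and $u_Y-v_x-m^2U'p+U''h=0$. Let a bar denote the average over a period in $x$. Then
\begin{equation}\label{cons}
\frac d{dt}\int_0^\infty\overline{u^2+v^2+m^2p^2}\,dY=-2\int_0^\infty U'\,\overline{uv}\,dY,\qquad
\p_t\,\overline{2m^2pu+U''h^2}=-2\p_Y\overline{uv}.
\end{equation}
The first identity gives
\begin{equation}\label{growth}
\Re s\le\tfrac12\|U'\|_\infty .
\end{equation}

{\bf Proof of Theorem \ref{T1}(ii):}
By \eqref{cons}, the quantity
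\[
\int_0^\infty\overline{u^2+v^2+m^2p^2+2m^2(U-1)pu+(U-1)U''h^2}\,dY
\]
is constant in time. It is also proportional to $e^{2t\Re s}$, so it vanishes. Since $m|U-1|\le1$ and $(U-1)U''\ge0$, it dominates $\int\overline{v^2}$. Hence $h=0$, and then $p=0$. \qed

\section{Reformulation and linear estimates}\label{S3}
From now on $U_s$ satisfies the assumptions of Theorem \ref{T2}. We divide $t,x,y$ by $\mu=\sqrt\nu$ and call the new variables $t,x,Y$. The original time is $\tau=\mu t$. In the new variables, \eqref{NS} holds with viscosity $\mu$, and the force of the shear flow is $\mu f(\mu t,Y)e_1$.

\subsection{Coordinates moving with the gas}
Let $\psi$ and $h$ be functions of $(t,x,z)$ that vanish at $z=0$. Put $U=U_s(\mu t,z)$, $J=1+h_z$ and $M=1+\psi_x$. If $J,M>0$, the formulas
\begin{equation}\label{flow}
Y=z+h,\qquad \rho=\frac MJ,\qquad u=\frac{U-\psi_t}{M},\qquad v=h_t+uh_x
\end{equation}
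define a flow in the half-plane. We call it \emph{the flow generated by} $(\psi,h)$.

In the variables $(t,x,z)$, the material derivative and the physical gradient are
\[
\cD=\p_t+u\p_x,\qquad \nabla=e_1\p_x+J^{-1}\mathbf n\,\p_z,\qquad \mathbf n=(-h_x,1).
\]
The flow satisfies the no-slip condition. It also satisfies the continuity equation exactly, since
\[
J\big(\p_t|_Y\rho+\nabla\cdot(\rho\bu)\big)=M_t+(Mu)_x=0 .
\]
We define its \emph{residual} by
\[
\mathbf R=\cD\bu+\rho^{-1}\big(\nabla P(\rho)-\mu\cV\bu\big)-\mu f(\mu t,Y)e_1 .
\]

It is convenient to treat the velocity and the pressure as additional unknowns. Let $W=(w,\psi,h,p)$, and define $\varrho$ near $0$ by $P(\varrho(p))=P(1)+p$, so that $\varrho'(0)=m^2$. With $u=U+w$, $v=\cD h$ and $\bu=(u,v)$, put
\begin{equation}\label{F}
\begin{aligned}
\cF_1(W)&=\psi_t+U\psi_x+Mw,\qquad\qquad \cF_2(W)=J\varrho(p)-M,\\
(\cF_3,\cF_4)(W)&=M\cD\bu+Jp_xe_1+p_z\mathbf n-\mu J\cV\bu-\mu Mf(\mu t,z+h)e_1 .
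\end{aligned}
\end{equation}
Then $\cF(0)=0$. If $\cF_1=\cF_2=0$, then $\bu$ and $\varrho(p)$ agree with \eqref{flow}, and $(\cF_3,\cF_4)=M\mathbf R$.

\subsection{The linear problem}
By \eqref{growth}, the supremum of $\Re s$ over all unstable modes of $U_0$ and all real $k$ is finite. Fix a mode with wave number $\alpha>0$ and exponent $s_1$, such that $\gamma:=\Re s_1$ exceeds half of this supremum.

We say that $(k,s)$ has \emph{degree} $n\ge2$ if
\[
k=(j-l)\alpha,\qquad s=js_1+l\bar s_1,\qquad j,l\ge0,\quad j+l=n .
\]
For such pairs $U_0$ has no unstable mode. We say that $(k,s)$ has degree $1$ if $k=\alpha$ and $|s-s_1|\le\vartheta_0$, where $\vartheta_0$ is small. In all cases $\omega=s+ikU_0(z)$ satisfies $\Re\omega\gtrsim n$, and $\omega$, its derivatives and $k$ are $O(n)$. The boundary condition will be
\begin{equation}\label{bc}
h(0)=0\quad\text{if }n\ge2,\qquad p(0)=0\quad\text{if }n=1 .
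\end{equation}
For a small $\kappa\in(0,1)$, define
\[
|g|_0=\sup_{z\ge0}e^{\kappa z}|g(z)|,\qquad |g|_i=\sum_{j\le i}\ell^j|g^{(j)}|_0,\qquad \ell=\sqrt{\mu/n}.
\]

\begin{lemma}\label{Lac}
If $\kappa$ and $\vartheta_0$ are small, then at every degree the system
\[
h'+(m^2+k^2/\omega^2)p=g_1,\qquad p'+\omega^2h=ng_2
\]
with \eqref{bc} has a unique decaying solution. It satisfies
\[
n|h|_0+|p|_0\lesssim\min\Big\{|g|_0,\ n\int_0^\infty e^{\kappa z}|g|\,dz\Big\},\qquad g=(g_1,g_2).
\]
\end{lemma}
\begin{proof}
For $V=(nh,p)$, the system reads $V'=n\mathsf A(z)V+ng$. The matrix $\mathsf A$ has eigenvalues $\pm\beta/n$, where $\beta^2=m^2\omega^2+k^2$. For $t\ge0$,
\[
|\beta^2+t|=\big|m\omega+i\sqrt{k^2+t}\big|\,\big|m\omega-i\sqrt{k^2+t}\big|\ge m^2(\Re\omega)^2 .
\]
So we may choose $\Re\beta\simeq|\beta|\simeq n$. The eigenvectors are $(n\beta/\omega^2,\mp1)$, and $|n\beta/\omega^2|\simeq1$.

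After diagonalization, the system has diagonal part $\pm\beta$ and a coupling of size $O(1)$. The decaying direction is uniformly transversal to $\{h=0\}$. For large $n$, a Neumann series therefore gives a Green function bounded by $Ce^{-cn|z-z'|}$.

For bounded $n$ there are only finitely many pairs of degree at least two. For each of them, and for degree one, $\mathsf A$ converges to a hyperbolic matrix as $z\to\infty$. So the system has an exponential dichotomy on $\R_+$ with a one-dimensional stable space \cite{Co}.

If $n\ge2$, the decaying solution has $h(0)\ne0$, because there is no unstable mode. If $n=1$ and $s=s_1$, it has $h(0)=0$ and hence $p(0)\ne0$; this persists for $s$ near $s_1$. In both cases we obtain the same bound on the Green function. The estimate follows if $\kappa<c$.
\end{proof}

For degree one, let $(h^0,p^0)$ be the decaying solution of the homogeneous system with $p^0(0)=1$, and put $\mathsf e(s)=h^0(0)$. The stable space depends holomorphically on $s$ throughout $\{\Re s>0\}$. By \eqref{growth}, its zeros $h(0)=0$ are therefore isolated. Reducing $\vartheta_0$, we obtain
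\begin{equation}\label{evans}
\mathsf e(s)=(s-s_1)^d\,\mathsf e_0(s),\qquad d\ge1,
\end{equation}
with $\mathsf e_0$ holomorphic and nonvanishing for $|s-s_1|\le\vartheta_0$.

The principal part of the linearization of \eqref{F} is
\begin{equation}\label{L}
\cL(k,s)W=\big(\omega\psi+w,\ \ h'+m^2p-ik\psi,\ \ \omega w+ikp-\mu w'',\ \ \omega^2h+p'\big).
\end{equation}
We use the norms
\begin{align*}
[W]_n&=n|w|_4+n^2|\psi|_4+n^2|h|_0+n|h'|_3+n|p|_0+|p'|_2,\\
[F]_n^*&=n|F_1|_4+n|F_2|_3+|F_3|_2+|F_4|_2 .
\end{align*}

\begin{proposition}\label{Plin}
There is $\eps_0>0$ such that the following statements hold when $\mu n\le\eps_0$.
\begin{itemize}
\item[(i)] If $F_1(0)=0$, the problem $\cL(k,s)W=F$, with $w(0)=\psi(0)=0$ and \eqref{bc}, has a unique solution. It satisfies $[W]_n\lesssim[F]^*_n$.
\item[(ii)] For degree one, the problem $\cL(\alpha,s)W=0$, with $w(0)=\psi(0)=0$ and $p(0)=1$, has a solution $\Phi(s)$. It is holomorphic in $s$, and $[\Phi(s)]_1\lesssim1$. Its components satisfy
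\[
(h,p)=(h^0,p^0)+O(\sqrt\mu),\qquad w=-i\alpha p^0/\omega+O\big(\sqrt\mu+e^{-cz/\sqrt\mu}\big).
\]
\end{itemize}
\end{proposition}
\begin{proof}
A solution of $\omega w-\mu w''=g$ satisfies $(\Re\omega)|w|-\mu|w|''\le|g|$ in the sense of distributions. By comparison,
\begin{equation}\label{heat}
e^{\kappa z}|w(z)|\lesssim n^{-1}|g|_0+|w(0)|e^{-cz/\ell}.
\end{equation}
Let $\mathcal Hg$ denote the decaying solution with $w(0)=0$, which exists by the Lax--Milgram theorem.

Let $|p|_0+n^{-1}|p'|_0\le1$, and let $\tilde p$ be a one-sided mollification of $ikp/\omega$ at scale $\ell$. Then $|\tilde p-ikp/\omega|_0\lesssim n\ell$ and $\mu|\tilde p''|_0\lesssim n^2\ell$. Applying \eqref{heat} to $\mathcal H(-ikp)+\tilde p$, we find
\begin{equation}\label{flat}
\mathcal H(-ikp)=-ikp/\omega+w^\flat[p],\qquad e^{\kappa z}\big|w^\flat[p](z)\big|\lesssim n\ell+e^{-cz/\ell}.
\end{equation}

Now substitute $w=\mathcal H(F_3-ikp)$ and $\psi=(F_1-w)/\omega$ into \eqref{L}. We obtain
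\[
h'+\Big(m^2+\frac{k^2}{\omega^2}\Big)p=F_2+\frac{ik}\omega\big(F_1-\mathcal HF_3-w^\flat[p]\big),\qquad p'+\omega^2h=F_4 .
\]
Use the first bound of Lemma \ref{Lac} for the term $n\ell$ in \eqref{flat}, and the second bound for the exponential. The contribution of $w^\flat[p]$ to $n|h|_0+|p|_0+n^{-1}|p'|_0$ is then at most
\[
Cn\ell\,\big(|p|_0+n^{-1}|p'|_0\big).
\]
Since $n\ell=\sqrt{\mu n}$ is small, a contraction argument gives a unique solution, with
\[
n^2|h|_0+n|p|_0+|p'|_0+n|w|_0\lesssim[F]_n^* .
\]

The third equation bounds $\ell^2w''$, and interpolation bounds $\ell w'$. The first two equations then bound $\psi$ and $h'$. Differentiating the equations gives the remaining terms of $[W]_n$, because $\ell\le1/n$. This proves (i). For (ii), add $(h^0,p^0)$ to the solution in the same contraction argument, and use \eqref{flat}.
\end{proof}

\section{Construction of approximate solutions}\label{S4}
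\subsection{Power series}
We introduce small parameters $\vartheta,r,\eps$, to be fixed in this order, and set
\[
N=\lfloor\eps/\mu\rfloor,\qquad \eps_1=\sqrt\eps+r+\eps/r,\qquad \alpha_\nu=\mu k_\nu=\alpha+O(\mu).
\]
Afterwards we fix a small amplitude $\delta_0$, and finally we let $\mu$ be small. In Lemma \ref{Lnl} and Proposition \ref{Pone}, the constants do not depend on these parameters.

With $d$ as in \eqref{evans}, consider series in $a\in\mathbb C^d$, $\bar a$ and $\tau$:
\[
g=\sum g_{\mathbf j\mathbf lq}(z)\,a^{\mathbf j}\bar a^{\mathbf l}\tau^q,\qquad n:=|\mathbf j|+|\mathbf l|\ge1,\quad q\ge0 .
\]
To each monomial we attach $k=(|\mathbf j|-|\mathbf l|)\alpha$ and $s=|\mathbf j|s_1+|\mathbf l|\bar s_1$. The operator $\cL$ acts on its coefficient as $\cL(k,s)$. Monomials of degree one in $\bar a$ are treated by complex conjugation. Define
\[
\|g\|_{\theta,i}=\sum n^\theta|g_{\mathbf j\mathbf lq}|_i\,r^q,\qquad
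\|W\|_{\mathbb X}=\sum[W_{\mathbf j\mathbf lq}]_n\,r^q,\qquad
\|F\|_{\mathbb Y}=\sum[F_{\mathbf j\mathbf lq}]^*_n\,r^q .
\]
Let $\pi$ be the projection that keeps the monomials with $n\le N$ and $q\le N$.

Let $b_1,\dots,b_d$ be polynomials in $\tau$ of degree at most $N$, with $\|b\|:=\sum_{i,q}|b_{iq}|r^q\le\vartheta$. Define a matrix $B(\tau)$ by
\[
(Ba)_i=s_1a_i+\vartheta a_{i+1}\quad(i<d),\qquad (Ba)_d=s_1a_d+b(\tau)\cdot a .
\]
We shall evaluate the series at
\begin{equation}\label{eval}
\tau=\mu t,\qquad a=\mathsf a(t)e^{i\alpha_\nu x},\qquad \dot{\mathsf a}=B(\mu t)\mathsf a .
\end{equation}
Accordingly, $\p_t$ and $\p_x$ act on series as the derivations
\[
\p_t=\mu\p_\tau+Ba\cdot\nabla_a+\overline{Ba}\cdot\nabla_{\bar a},\qquad
\p_x=i\alpha_\nu(a\cdot\nabla_a-\bar a\cdot\nabla_{\bar a}).
\]
By (H), $\cF(W)$ is then again a series.

\begin{lemma}\label{Lnl}
For $W=\pi W$ with $\|W\|_{\mathbb X}$ less than a fixed small constant,
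\[
\cF(W)=\cL W+\cK W+\cQ(W).
\]
Here $\cK$ is linear and preserves the degree $n$, and $\cQ$ is analytic and at least quadratic. Moreover,
\[
\|\cK W\|_{\mathbb Y}\lesssim(\vartheta+\eps_1)\|W\|_{\mathbb X},\qquad
\|\cQ(W)-\cQ(W')\|_{\mathbb Y}\lesssim(\|W\|_{\mathbb X}+\|W'\|_{\mathbb X})\|W-W'\|_{\mathbb X}.
\]
\end{lemma}
\begin{proof}
The length $\ell$ decreases with the degree, and $n_1+n_2\le2n_1n_2$. So $\|\cdot\|_{0,i}$ and $\|\cdot\|_{1,i}$ are algebra norms, up to a constant. Analytic functions therefore act on small balls. By (H), $U$ and its derivatives are bounded multipliers, and multiplication by $U-U_0$ has norm $O(r)$. Also $f(\tau,z+h)$ is an analytic function of $h$.

On series of degree $n$ that are polynomials of degree at most $2N$ in $\tau$, we have $\|\mu\p_\tau\|\le2\eps/r$. Hence, on such series,
\begin{equation}\label{deriv}
\|\p_t-s\|\lesssim(\vartheta+\eps_1)n,\qquad \|\p_x-ik\|\lesssim\mu n .
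\end{equation}
We expand all derivatives in \eqref{F} so that they fall on components of $W$ or on $U$. At most two time derivatives fall on any factor, so \eqref{deriv} applies.

The assertions for $\cF_1$ and $\cF_2$ follow at once, because $w,\psi_t,\psi_x$ are bounded in $\|\cdot\|_{1,4}$ and $h_z,p$ are bounded in $\|\cdot\|_{1,3}$.

For $\cF_3$ and $\cF_4$, let $\p$ denote $\p_x$ or $\p_z$. The following quantities are $O(\|W\|_{\mathbb X})$ in the algebra $\|\cdot\|_{0,2}$:
\begin{equation}\label{list1}
\begin{gathered}
h,\ w,\ \psi_x,\ h_t,\ h_x,\ h_z,\ p\quad\text{and their first derivatives in }t,x;\\
p_z,\qquad \sqrt\mu\,w_z,\qquad \sqrt\mu\,h_{zz},\qquad \mu w_{zz}.
\end{gathered}
\end{equation}
Since $\mu n\le\eps$, the quantities
\begin{equation}\label{list2}
\mu w_{xx},\qquad \mu w_{xz},\qquad \mu\p^2h_t,\qquad \mu\p^2h_x
\end{equation}
are $O(\sqrt\eps\,\|W\|_{\mathbb X})$ in the same algebra. For example,
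\[
\mu n|h''|_2\le\mu n\ell^{-1}|h'|_3=\sqrt{\mu n}\;n|h'|_3 .
\]

The term $\mu J\cV\bu$ is a combination of $\mu\p^2\bu$ and $(\sqrt\mu\,\p^2h)(\sqrt\mu\,\p\bu)$, with coefficients analytic in $(h_x,h_z)$. Furthermore,
\begin{gather*}
\p v=\p h_t+u\,\p h_x+\p u\,h_x,\qquad \p^2v=\p^2h_t+u\,\p^2h_x+2\,\p u\,\p h_x+\p^2u\,h_x,\\
\cD v=h_{tt}+2uh_{xt}+u^2h_{xx}+(\cD u)h_x .
\end{gather*}
So $\cF_3$ and $\cF_4$ are analytic functions of \eqref{list1} and \eqref{list2}. This gives the bound on $\cQ$. Their linear parts are
\[
(\p_t+U\p_x)w+p_x-\mu w_{zz}\qquad\text{and}\qquad(\p_t+U\p_x)^2h+p_z,
\]
plus terms from \eqref{list2}, plus terms from \eqref{list1} multiplied by $O(\sqrt\mu)$. Together with \eqref{deriv}, this gives the bound on $\cK$.
\end{proof}

\subsection{The terms of degree one}
\begin{proposition}\label{Pone}
If $\vartheta$ is small and $\eps_1\ll\vartheta^d$, there exist $b$ as above and a series $W_1=\pi W_1$, linear in $a$, such that
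\[
\pi(\cL+\cK)W_1=0,\qquad (w,\psi,h,p)|_{z=0}=(0,0,0,a_1),\qquad \|W_1-a_1\Phi(s_1)\|_{\mathbb X}\lesssim\vartheta+\eps_1 .
\]
\end{proposition}
\begin{proof}
First drop the condition $h|_{z=0}=0$. By Proposition \ref{Plin}, Lemma \ref{Lnl} and a Neumann series, there is a unique solution $W_1[b]$ for each $\|b\|\le\vartheta$. It is holomorphic in $b$ and satisfies the stated bound. Its trace $E(b)=h|_{z=0}$ belongs to the space of linear forms in $a$ whose coefficients are polynomials in $\tau$ of degree at most $N$. We give this space the same weighted $\ell^1$ norm as $b$. It remains to solve $E(b)=0$.

On this space let $\cB=\pi(Ba\cdot\nabla_a)$. Then
\[
\|\cB-s_1\|\le\vartheta,\qquad (\cB-s_1)^da_1=\vartheta^{d-1}\,b\cdot a .
\]
Since $\cL(\alpha,s)$ is a polynomial in $s$, the series
\[
\widetilde W=\frac1{2\pi i}\oint_{|s-s_1|=2\vartheta}\Phi(s)\,(s-\cB)^{-1}a_1\,ds
\]
solves $\cL(\alpha,\cB)\widetilde W=0$. It is bounded, and it has the same traces of $w,\psi,p$ as $W_1[b]$.

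The proof of Lemma \ref{Lnl} shows that $\pi(\cL+\cK)-\cL(\alpha,\cB)$ has norm $O(\eps_1)$. Indeed, the only terms of size $\vartheta$ in $\cK$ come from $\cB-s_1$. Hence $W_1[b]=\widetilde W+O(\eps_1)$. By Proposition \ref{Plin}(ii) and \eqref{evans},
\[
\mathsf e_0(\cB)^{-1}E(b)=\vartheta^{d-1}\,b\cdot a+O(\eps_1).
\]
Thus $E(b)=0$ has the form $b=\mathcal T(b)$, where $\mathcal T$ is holomorphic on the ball $\|b\|<\vartheta$ and bounded by $C\eps_1\vartheta^{1-d}\ll\vartheta$. By Cauchy's estimates, $\mathcal T$ is a contraction of the ball of radius $\vartheta/2$ into itself.
\end{proof}

\subsection{The nonlinear series}
Fix this $b$. We seek
\[
W=\delta_0(W_1+\overline{W_1})+W',
\]
where $W'=\pi W'$ contains only degrees $n\ge2$ and has $w=\psi=h=0$ at $z=0$. The equation $\pi\cF(W)=0$ becomes
\[
W'=-\cL^{-1}\pi\Big(\cK W'+\cQ\big(\delta_0(W_1+\overline{W_1})+W'\big)\Big).
\]
By Proposition \ref{Plin} and Lemma \ref{Lnl}, the right side is a contraction for small $\delta_0$. We obtain a solution, real by uniqueness, with
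\begin{equation}\label{Wbound}
\|W\|_{\mathbb X}\lesssim\delta_0,\qquad \|W'\|_{\mathbb X}\lesssim\delta_0^2,\qquad \|\cF(W)\|_{\mathbb Y}\lesssim1 .
\end{equation}

Given $T\le r/2$, put $t_*=T/\mu$, and let $\mathsf a$ solve \eqref{eval} with $\mathsf a(t_*)=(\frac12,0,\dots,0)$. We may assume $\vartheta\le\gamma/2$. Then
\[
\max_i|\mathsf a_i(t)|\le\tfrac12\mathcal A(t),\qquad \mathcal A(t):=e^{-\gamma(t_*-t)/2},\qquad 0\le t\le t_* .
\]
Let $(\rho^a,\bu^a)$ be the flow generated by the components $(\psi,h)$ of $W$, evaluated along \eqref{eval}. Let $\mathbf R$ be its residual, and put $\delta=m^2\delta_0$. In the next statement, derivatives are taken in the Eulerian variables $(t,x,Y)$.

\begin{proposition}\label{Papp}
The following statements hold on $[0,t_*]$.
\begin{itemize}
\item[(i)] We have $|\rho^a-1|\lesssim\delta$ and $|\bu^a|\lesssim1$. The derivatives of $(\rho^a,\bu^a)$ of order $i=1,2,3$ are $O(\mu^{-i/2})$, and
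\begin{equation}\label{grad}
|\nabla\bu^a|+\mu|\nabla^2\bu^a|\lesssim1+\mu^{-1/2}\mathcal A(t).
\end{equation}
The difference $(\rho^a-1,\bu^a-\bu_s)$ and its derivatives up to order three are bounded by $\mu^{-C}\mathcal A(t)e^{-\kappa Y}$.
\item[(ii)] The residual $\mathbf R$ and its first derivatives are bounded by $\mu^{-C}2^{-N}e^{-\kappa Y}$.
\item[(iii)] At $t=t_*$,
\[
\sup_x|\rho^a|_{Y=0}-1-\delta\cos(\alpha_\nu x)|\le\delta/4,\qquad \|\bu^a-\bu_s\|_{L^\infty}\ge2c\,\delta .
\]
\end{itemize}
\end{proposition}
\begin{proof}
Along \eqref{eval}, a monomial is bounded by $2^{-n-q}\mathcal A^nr^q$. A derivative in $t$ or $x$ costs a factor $C(n+q)$. A derivative in $z$ costs $\sqrt{n/\mu}$, within the range covered by the norms.

The series $\cF(W)$ contains only monomials with $n>N$ or $q>N$. By \eqref{Wbound}, it is therefore bounded by $\mu^{-C}2^{-N}e^{-\kappa z}$. The same bound holds for its derivatives, with at most four derivatives in $z$ for $\cF_1$, three for $\cF_2$, and two for $\cF_3,\cF_4$.

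Now
\[
u^a=U+w-\cF_1/M,\qquad \rho^a=\varrho(p)-\cF_2/J .
\]
Comparing the definition of $\mathbf R$ with \eqref{F} gives (ii). Statement (i) follows from \eqref{Wbound}, since $\p_Y=J^{-1}\p_z$, $|h|\lesssim\delta$, and $J$ is close to $1$.

At $t=t_*$ and $z=0$, Proposition \ref{Pone} gives $p=\delta_0\cos(\alpha_\nu x)+O(\delta_0^2)$. This proves the first bound in (iii). At a small fixed height $z=z_0$ we have $h=O(\delta_0z_0)$. By Propositions \ref{Pone} and \ref{Plin}(ii),
\[
u^a-U_s(T,Y)=\delta_0\Re\big(-i\alpha s_1^{-1}e^{i\alpha_\nu x}\big)+O\big(\delta_0(z_0+\vartheta+\eps_1+\delta_0)\big)
\]
for small $\mu$. This proves the second bound.
\end{proof}

To obtain smooth data, we use only finitely many degrees. Let $W^K=(w^K,\psi^K,h^K,p^K)$ be the part of $W$ of degree $n\le K$, where $K$ is fixed. Let $\chi(t)\in[0,1]$ be a smooth function whose derivatives are bounded independently of $\mu$.

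\begin{lemma}\label{Ltr}
The flow generated by $(\chi\psi,\chi h)$ satisfies Proposition \ref{Papp}(i). The flow generated by $(\chi\psi^K,\chi h^K)$ is smooth. Its difference from the shear flow, its residual, and each of their derivatives are bounded by $\mu^{-C}\mathcal Ae^{-\kappa Y}$. The two flows, and also their residuals, differ by at most $\mu^{-C}\mathcal A^{K+1}e^{-\kappa Y}$.
\end{lemma}
\begin{proof}
The first assertion is proved as in Proposition \ref{Papp}. Let $W_n$ denote the part of $W$ of degree $n$. We claim that $\|\p_z^iW_n\|_{\mathbb X}\le\mu^{-C(i,n)}$.

We use induction on $n$, and then on $i$. The series $W_n$ solves $\pi(\cL+\cK)W_n=F$, where $F$ depends only on lower degrees. A forward difference quotient of $\p_z^{i-1}W_n$ solves the same system. Its source and its boundary values are bounded by $\mu^{-C}$, by the induction hypothesis. Subtract $e^{-z}$ times the boundary values, and apply Proposition \ref{Plin}(i) and the smallness of $\cK$. This proves the claim, and with it the second assertion.

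In the variables $(t,x,z)$, the two flows and their residuals differ by at most $\mu^{-C}\mathcal A^{K+1}e^{-\kappa z}$. So do the two maps $z\mapsto Y$. The truncated flow and its residual have Lipschitz constants at most $\mu^{-C}$. The same bound therefore holds in Eulerian variables.
\end{proof}

\section{Nonlinear instability}\label{S5}
We keep the rescaled variables, in which the period is $2\pi/\mu$. Throughout this section $t_*\ge\mu^{-1/2}$, which is the condition $T\ge\nu^{1/4}$. Consequently $e^{-ct_*}$ is smaller than every power of $\mu$.

\subsection{Stability of the approximate solutions}
\begin{proposition}\label{Pstab}
If $\delta$ is small, there is a constant $C_1$ such that the following holds for every $c>0$ and all small $\mu$. Let $(\rho^a,\bu^a)$ solve the rescaled system \eqref{NS} on $[0,t_*]$ with force $\bF^a$, and satisfy Proposition \ref{Papp}(i). Let $(\rho_0,\bu_0)$ be a datum with $\bu_0|_{Y=0}=\mathbf0$, and let $\bF$ be a force, both admissible for the local theory. Put $V_0=(\rho_0-\rho^a(0),\bu_0-\bu^a(0))$ and $\mathbf g=\bF-\bF^a$. Assume that
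\begin{align}
\|V_0\|+\sup_t\|\mathbf g\|&\le e^{-(C_1+1)t_*},\label{low}\\
\|V_0\|_{H^2}+\sup_t\big(\|\mathbf g\|_{H^1}+\|\mathbf g_t\|\big)&\le e^{-ct_*}.\label{high}
\end{align}
Then the strong solution exists on $[0,t_*]$, and $\|(\rho-\rho^a,\bu-\bu^a)\|_{L^\infty}\le\mu$.
\end{proposition}
\begin{proof}
Put $\bv=\bu-\bu^a$ and $\sigma=\log(\rho/\rho^a)$.

\smallskip
\underline{\it Step 1. Low order estimate.} Suppose that $\frac12\le\rho\le2$. For a function $\Psi$, write
\[
\Psi(\rho|\rho^a)=\Psi(\rho)-\Psi(\rho^a)-\Psi'(\rho^a)(\rho-\rho^a).
\]
Let $H''=P'/\rho$, and define
\[
\mathcal E=\int\tfrac12\rho|\bv|^2+H(\rho|\rho^a)\simeq\|(\sigma,\bv)\|^2 .
\]
Both flows satisfy the continuity equation and the no-slip condition. The relative energy identity \cite{FJN} therefore reads
\begin{multline*}
\frac{d\mathcal E}{dt}+\mu\int\big(|\nabla\bv|^2+\lambda(\div\bv)^2\big)\\
=\int\rho\,\bv\cdot\mathbf g-\rho\,\bv\cdot(\bv\cdot\nabla)\bu^a-P(\rho|\rho^a)\div\bu^a-\frac{\rho-\rho^a}{\rho^a}\,\bv\cdot\mu\cV\bu^a .
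\end{multline*}
The integral of the right side of \eqref{grad} over $[0,t_*]$ is at most $C(t_*+\mu^{-1/2})\le2Ct_*$. By Gronwall's inequality, there is a constant $C_1$ such that
\[
\mathcal E^{1/2}\lesssim e^{C_1t_*}\big(\|V_0\|+t_*\sup_t\|\mathbf g\|\big).
\]
By \eqref{low},
\begin{equation}\label{L2}
\|(\sigma,\bv)\|\lesssim t_*e^{-t_*}.
\end{equation}

\smallskip
\underline{\it Step 2. Estimates on high order derivatives.} We divide $t,x,Y$ by $\mu$ once more, so that the viscosity is one. Norms change only by powers of $\mu$. The derivatives of $(\rho^a,\bu^a)$ of orders one to three are now $O(\mu^{1/2})$. The constants below do not depend on the period.

Let a dot denote $\p_t+\bu\cdot\nabla$, and put $c_s^2=P'(1)$. Then
\begin{equation}\label{err}
\dot\sigma+\div\bv=G_1,\qquad \bv_t+c_s^2\nabla\sigma-\cV\bv=G_2,
\end{equation}
where $G_1=-\bv\cdot\nabla\log\rho^a$ and
\begin{align*}
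G_2={}&(\rho^{-1}-1)\cV\bv-(P'(\rho)-c_s^2)\nabla\sigma-\bu\cdot\nabla\bv-\bv\cdot\nabla\bu^a\\
&-(P'(\rho)-P'(\rho^a))\nabla\log\rho^a+\big(\rho^{-1}-(\rho^a)^{-1}\big)\cV\bu^a+\mathbf g .
\end{align*}
Define
\begin{gather*}
\mathsf E=\|(\sigma,\bv)\|_{H^2}^2,\qquad
\mathsf D=\|\sigma\|^2_{H^2}+\|\bv\|^2_{H^3}+\|\bv_t\|_{H^1}^2,\\
\mathsf Z=\|(\sigma,\bv)\|^2+\|\mathbf g\|^2_{H^1}+\|\mathbf g_t\|^2 .
\end{gather*}
We work on an interval on which $\mathsf E\le\eta_0^2$. We write $\mathsf N$ for any quantity that is bounded by $\eta\mathsf D+C_\eta\mathsf Z$ for arbitrary $\eta>0$, provided that $\eta_0,\delta,\mu$ are small in terms of $\eta$.

By interpolation and \eqref{err}, the squares of $\|\sigma\|_{H^1}$, $\|\bv\|_{H^2}$, $\|\sigma_t\|$ and $\|\bv_t\|$ are of type $\mathsf N$. The top order terms of $G_2$ have coefficients of size $O(\delta+\eta_0)$. The two-dimensional Sobolev inequalities then give
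\[
\|G_1\|^2_{H^2}+\|G_2\|^2_{H^1}+\|\p_tG_2\|^2_{H^{-1}}+\sum_{|\beta|\le2}\big\|[\p^\beta,\bu\cdot\nabla]\sigma\big\|^2+\|\div\bu\|_\infty\|\sigma\|_{H^2}^2\le\mathsf N .
\]

Differentiate the second equation of \eqref{err} in $t$ and test with $\bv_t$. Apply $\p_x^2$ to \eqref{err} and test with $(c_s^2\sigma_{xx},\bv_{xx})$. Adding the results, we obtain
\begin{equation}\label{h1}
\frac d{dt}\big(\|\bv_t\|^2+c_s^2\|\sigma_{xx}\|^2+\|\bv_{xx}\|^2\big)+\|\nabla\bv_t\|^2+\|\nabla\bv_{xx}\|^2\le\mathsf N .
\end{equation}

The normal component of the momentum equation is
\[
c_s^2\sigma_Y-(1+\lambda)\p_Y\div\bv=-\p_tv_2+\p_x(\p_xv_2-\p_Yv_1)+G_2\cdot e_2 .
\]
Apply $\p\in\{\p_x,\p_Y\}$. By the first equation of \eqref{err}, we may replace $-\p\p_Y\div\bv$ by the material derivative of $\p\sigma_Y$, with an error whose squared norm is of type $\mathsf N$. Now square and integrate. Since $\bu$ vanishes at the wall, we obtain
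\begin{equation}\label{h2}
\frac d{dt}\|\p\sigma_Y\|^2+c\|\p\p_Y\div\bv\|^2\le C\big(\|\nabla\bv_t\|^2+\|\p\nabla\bv_x\|^2\big)+\mathsf N .
\end{equation}
As usual, the transport identities are justified by mollification.

Finally, regard $\bv_x$ and $\bv$ as solutions of the Stokes system with prescribed divergence. Summing the local interior and boundary estimates \cite[Chapter IV]{Ga} over unit cells, we obtain
\begin{align}
\|\nabla^2\bv_x\|^2&\le C\big(\|\nabla\p_x\div\bv\|^2+\|\nabla\bv_t\|^2\big)+\mathsf N,\label{h3}\\
\|\nabla^3\bv\|^2+\|\nabla^2\sigma\|^2&\le C\big(\|\nabla^2\div\bv\|^2+\|\nabla\bv_t\|^2\big)+\mathsf N .\label{h4}
\end{align}

Consider, in this order, \eqref{h1}, \eqref{h2} with $\p=\p_x$, \eqref{h3}, \eqref{h2} with $\p=\p_Y$, and \eqref{h4}. Apart from $\mathsf N$, each right side is controlled by the dissipation in the preceding inequalities. Add them with successively smaller weights, and then fix $\eta$. This yields
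\[
\frac{d\mathsf Y}{dt}+c\,\mathsf D\le C\mathsf Z,\qquad \mathsf Y\simeq\|\nabla^2\sigma\|^2+\|\bv_t\|^2+\|\bv_{xx}\|^2\lesssim\mathsf D .
\]
Hence $\mathsf Y\lesssim\mathsf Y(0)+\sup\mathsf Z$. By \eqref{err} and elliptic regularity for $\cV$, we have $\mathsf E\lesssim\mathsf Y+\mathsf Z$ and $\mathsf Y\lesssim\mathsf E+\mathsf Z$. Therefore
\begin{equation}\label{damp}
\sup\mathsf E\lesssim\mathsf E(0)+\sup\mathsf Z ,
\end{equation}
with a constant independent of the length of the time interval.

\smallskip
\underline{\it Step 3. Continuation.} On the maximal interval on which $\mathsf E\le\eta_0^2$, we have $\frac12\le\rho\le2$. There, \eqref{high}, \eqref{L2} and \eqref{damp} show that $\mathsf E$ is smaller than every power of $\mu$. So this interval is the whole time interval. The embedding $H^2\subset L^\infty$ completes the proof.
\end{proof}

We now fix an integer $K$ and a time $T_0\le r/2$ such that
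\begin{equation}\label{KT}
K\gamma/4\ge C_1+2,\qquad (C_1+2)T_0\le\eps/2 .
\end{equation}
Then $2^{-N}\le e^{-(C_1+2)t_*}$ for $T\le T_0$ and small $\mu$.

\subsection{Proof of Theorem \ref{T2}}
Let $(\rho^a,\bu^a)$ be the flow of Proposition \ref{Papp}, and take $\bF=\mu fe_1$. Then $\mathbf g=-\mathbf R$. By Proposition \ref{Papp}(ii) and \eqref{KT}, the conditions on $\mathbf g$ in \eqref{low} and \eqref{high} hold.

Consider the flow generated by $(\psi^K,h^K)$ at $t=0$. It depends on $x$ only through $a=\mathsf a(0)e^{i\alpha_\nu x}$. So we may regard it as a smooth function of $(a,\bar a,Y)$. By the proof of Lemma \ref{Ltr}, each derivative of its difference from the shear flow is bounded by $\mu^{-C}e^{-\kappa Y}$.

Let $(\tilde\rho_0,\tilde\bu_0)$ be the Taylor polynomial of order $K$ in $(a,\bar a)$ of this difference. It has no constant term, and $\tilde\bu_0$ vanishes at the wall. In the original variable $x$, it is a trigonometric polynomial of degree at most $Kk_\nu$. Moreover,
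\[
\|(\tilde\rho_0,\tilde\bu_0)\|_{H^j}\le\mu^{-C(j)}\mathcal A(0)=\mu^{-C(j)}e^{-\gamma t_*/2}.
\]
This gives \eqref{small} with $c=\gamma/4$. Together with Proposition \ref{Papp}(i), it also gives the condition on $V_0$ in \eqref{high}.

By Taylor's formula and Lemma \ref{Ltr}, $\|V_0\|\le\mu^{-C}\mathcal A(0)^{K+1}$. So \eqref{low} holds, by \eqref{KT}. Proposition \ref{Pstab} now shows that the strong solution exists up to time $T$ and stays within $\mu$ of $(\rho^a,\bu^a)$. Thus \eqref{big} follows from Proposition \ref{Papp}(iii). \qed

\subsection{Proof of Theorem \ref{T3}}
For the force $e_1$ and the datum $(1,\mathbf0)$, the solution is the shear flow with
\[
U_s(t,Y)=\int_0^t\operatorname{erf}\big(Y/2\sqrt{t'}\big)\,dt' .
\]
After the time shift $t\mapsto t-1$, it satisfies (H) with $f=1$, and its profile at the shifted time $0$ satisfies \eqref{mono}. By Theorem \ref{T1}, the preceding construction applies. From now on time is measured from this instant.

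Let $T_j=4^{-j}T_0$ for $j\ge1$. Given $\nu_j\le T_j^4$, to be chosen below, construct $W$ with $\nu=\nu_j$ and $T=T_j$. Choose smooth cut-offs in the rescaled time such that
\[
\chi=0\ \text{ for }t\le\tfrac{t_*}2,\qquad \chi=1\ \text{ for }t\ge\tfrac{t_*}2+1,\qquad
\tilde\chi=1\ \text{ for }t\le\tfrac{t_*}2+1,\qquad \tilde\chi=0\ \text{ for }t\ge\tfrac{t_*}2+2 .
\]
Let $(\rho^a,\bu^a)$ be generated by $(\chi\psi,\chi h)$, and let $\mathbf R^a$ be its residual. This flow coincides with the shear flow for $t\le t_*/2$. Let $\mathbf R^K$ be the residual of the flow generated by $(\chi\psi^K,\chi h^K)$.

Define $\bG_j$ to be the force $\tilde\chi\mathbf R^K$, expressed in the original variables. It is supported in $T_j/2\le t\le T_j$, and $\mathcal A\lesssim e^{-\gamma t_*/4}$ on its support. By Lemma \ref{Ltr}, every derivative of $\bG_j$ is bounded by
\[
\nu_j^{-C}e^{-\gamma T_j/(4\sqrt{\nu_j})}e^{-\kappa Y}.
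\]
We may therefore choose $\nu_j\downarrow0$ inductively so that
\begin{equation}\label{Gj}
\|\bG_j\|_{C^{j+j_0}}+\sup_t\big(\|\bG_j\|_{H^1}+\|\p_t\bG_j\|\big)\le\eta\,2^{-j}e^{-1/\nu_{j-1}},\qquad \nu_0:=1 .
\end{equation}
Then $\bG=\sum_j\bG_j$ is smooth with bounded derivatives. It vanishes before the shifted time $0$, and $\|\bG\|_{C^{j_0}}\le\eta$.

Fix a large $j$, take $\nu=\nu_j$, and consider the force $e_1+\bG$. Up to the shifted time $0$, the solution is the shear flow, so $V_0=0$. On $[0,T_j]$, the forces $\bG_i$ with $i<j$ vanish. By \eqref{Gj}, those with $i>j$ have total size at most $\eta e^{-1/\nu_j}$.

The remaining part of $\mathbf g$ is $\tilde\chi\mathbf R^K-\mathbf R^a$. Where $\chi\ne1$, it equals $\mathbf R^K-\mathbf R^a$. Where $\chi=1$, it equals $\tilde\chi(\mathbf R^K-\mathbf R)-(1-\tilde\chi)\mathbf R$. By Lemma \ref{Ltr} and Proposition \ref{Papp}(ii), its $L^2$ norm is at most
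\[
\mu^{-C}\big(e^{-(K+1)\gamma t_*/4}+2^{-N}\big).
\]
Its first derivatives are at most $\mu^{-C}(e^{-\gamma t_*/4}+2^{-N})$ in $L^2$, since this holds for each of its terms separately. By \eqref{KT}, the conditions \eqref{low} and \eqref{high} are satisfied.

Propositions \ref{Pstab} and \ref{Papp}(iii) give the asserted bound at $t_j=1+T_j$, after discarding finitely many $j$. In particular, the values of the density at $(t_j,0,0)$ and $(t_j,\pi/k_{\nu_j},0)$ differ by at least $\delta$, while both points tend to $(1,0,0)$. This excludes uniform convergence to a continuous function. \qed

\end{document}
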